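\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title{Minimal conductivity of disordered Dirac fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a massless Dirac operator in the plane with a stationary random electric potential conducts at every energy and every disorder strength: its Kubo conductivity tensor satisfies $\sqrt{\det\sigma}\geq e^2/\pi h$. The constant is optimal. Wave packets therefore spread at least diffusively, and dynamical localization fails in every energy interval. These results hold for any odd number of Dirac cones coupled by time-reversal invariant disorder, and they fail for an even number. We also prove a diffusive lower bound on the disordered surface of a three-dimensional strong topological insulator.
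\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Strong disorder usually stops the motion of a quantum particle. In 2007, several groups of physicists predicted an exception \cite{OGM07,BTBB07,RMOF07,NKR07}: an electric potential, however strong, should be unable to localize a single massless Dirac fermion in the plane. The operator in question is
\[
H=\begin{pmatrix} V & -i\partial_1-\partial_2\\ -i\partial_1+\partial_2 & V\end{pmatrix}\quad\text{on } L^2(\RR^2,\CC^2),
\]
where $V$ is a real random field. It models graphene with smooth disorder, as well as the surface of a strong topological insulator \cite{FKM07}. The prediction rests on field theory, numerics and a spectral flow argument. To our knowledge it has not been proved.

A related question is older. When $V=0$, the conductivity at zero energy equals $e^2/\pi h$, although the density of states vanishes there \cite{F86,LFSG94}. This number is called the minimal conductivity. Is it actually a minimum over all potentials and all energies?

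Theorem \ref{thm:1} shows that it is: the geometric mean of the two principal conductivities is always at least $e^2/\pi h$. We need no independence, smallness or smoothness of $V$. The bound comes from a statement about a single large square, Theorem \ref{thm:2}, which also covers deterministic potentials. Theorem \ref{thm:3} deduces that the mean square displacement grows at least linearly in time, in every energy interval. This proves the delocalization prediction in its dynamical form. Theorem \ref{thm:4} goes beyond the Dirac approximation and treats lattice topological insulators in a half-space.

\subsection{Dirac operators and their conductivity}\label{sec:setting}
We allow $N\geq1$ Dirac cones. Let $\gamma_1,\gamma_2,\gamma_3$ be the Pauli matrices, acting on the first factor of $\CC^2\otimes\CC^N=\CC^{2N}$. On $L^2(\RR^2,\CC^{2N})$, set
\[
D=-i\gamma_1\partial_1-i\gamma_2\partial_2,\qquad H=D+V,\qquad \TT\psi=i\gamma_2\overline{\psi}.
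\]
The time reversal $\TT$ is antiunitary, commutes with $D$, and satisfies $\TT^2=-1$. By a \emph{potential} we mean a locally bounded measurable map $V$ from $\RR^2$ to the Hermitian matrices that commute with $\TT$. For $N=1$, these are exactly the real scalar functions. For every potential, $H$ is selfadjoint on its maximal domain (Appendix \ref{app}).

\begin{assumption}\label{a1}
$N$ is odd, and $V$ is a jointly measurable random potential with
\[
\kappa:=\sup_{x\in\RR^2}\ \EE\int_{B_1(x)}|V(y)|^4\,dy<\infty.
\]
\end{assumption}

\begin{assumption}\label{a2}
The law of $V$ is invariant under translations by $\ZZ^2$.
\end{assumption}

Bounded alloy-type potentials and continuous stationary Gaussian fields satisfy both assumptions. Every bounded deterministic potential satisfies the first one.

Let $z=E+i\eta$ with $\eta>0$, and let $G=G(z)=(H-z)^{-1}$. For a square $\Lambda\subset\RR^2$ and $e\in\RR^2$, define
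\begin{equation}\label{eq:kubo}
\sigma_\Lambda(z)[e]=\frac{2\eta^2}{|\Lambda|}\,\EE\big\|\1_\Lambda G(\gamma\cdot e)G\big\|_2^2
=\frac{2\eta^2}{|\Lambda|}\,\EE\big\|\1_\Lambda[e\cdot x,G]\big\|_2^2 .
\end{equation}
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and the two expressions agree because $[x_j,G]=-iG\gamma_jG$. They are finite by Proposition \ref{prop:loc} below.

Under Assumption \ref{a2}, we let $\sigma(z)$ be the symmetric $2\times2$ matrix of the quadratic form $\sigma_Q(z)$, where $Q=[0,1)^2$. This is the Kubo--Greenwood conductivity at Fermi energy $E$ and level broadening $\eta$, in units of $e^2/h$; see for instance \cite{AW15}. The static conductivity corresponds to $\eta\to0$. In a regime of exponential dynamical localization, $\sigma(E+i\eta)$ tends to $0$ in this limit.

\subsection{Main results}

\begin{theorem}\label{thm:1}
Under Assumptions \ref{a1} and \ref{a2}, for all $E\in\RR$ and $\eta>0$,
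\[
\sqrt{\det\sigma(E+i\eta)}\ \geq\ \frac1\pi .
\]
\end{theorem}

If $N=1$ and the law of $V$ is invariant under a quarter turn, then $\sigma$ is a scalar, and the theorem reads $\sigma\geq1/\pi$. Equality holds for $V\equiv E$. The constant is optimal for every odd $N$, and there is no positive lower bound for even $N$; see \S\ref{sec:even}.

The same bound holds, up to a boundary term, in every large square.

\begin{theorem}\label{thm:2}
Under Assumption \ref{a1}, for each $z$ with $\operatorname{Im}z>0$ there is a constant $C$, depending only on $z,\kappa,N$, with the following property. If $\Lambda$ is a square of side $L\geq2$, with sides parallel to orthonormal vectors $e_1,e_2$, then
\begin{equation}\label{eq:box}
\sigma_\Lambda(z)[e_1]\cdot\sigma_\Lambda(z)[e_2]\ \geq\ \frac1{\pi^2}-\frac CL .
\end{equation}
Moreover, the spectrum of $H$ is almost surely equal to $\RR$.
\end{theorem}

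To deduce Theorem \ref{thm:1}, take for $e_1,e_2$ the eigenvectors of $\sigma(z)$. The square $\Lambda$ contains $L^2-O(L)$ integer translates of $Q$, and it meets $L^2+O(L)$ of them. By Assumption \ref{a2}, $\sigma_\Lambda(z)[e_j]\to\sigma_Q(z)[e_j]$ as $L\to\infty$. So the left-hand side of \eqref{eq:box} tends to $\det\sigma(z)$.

We turn to the dynamics. For a real $\varphi\in C_c^\infty(\RR)$, the mean square displacement is
\begin{equation}\label{eq:M}
M(\varphi,t)=\sum_{j=1}^2\EE\big\|x_j\,e^{-itH}\varphi(H)\1_Q\big\|_2^2 .
\end{equation}
Dynamical localization in an open interval requires $M(\varphi,\cdot)$ to be bounded for every $\varphi$ supported in that interval.

\begin{theorem}\label{thm:3}
Under Assumptions \ref{a1} and \ref{a2}, for every real $\varphi\in C_c^\infty(\RR)$,
\[
\liminf_{\tau\to\infty}\ \frac1{\tau^2}\int_0^\infty e^{-t/\tau}M(\varphi,t)\,dt\ \geq\ \frac2{\pi^2}\int_\RR\varphi(E)^2\,dE .
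\]
In particular $\limsup_{t\to\infty}M(\varphi,t)/t\geq 2\pi^{-2}\int\varphi^2$, and $H$ is not dynamically localized in any interval.
\end{theorem}

Our last result concerns lattice models, and $N$ is now arbitrary. Let $H_0$ be a selfadjoint, translation invariant, finite-range operator on $\ell^2(\ZZ^3,\CC^{2N})$. Assume that it commutes with $\TT$ and has no spectrum in $[-2g,2g]$, for some $g>0$. Let $\hat H_0$ be its compression to $\ZZ^2\times\NN$. The Bloch fibers $\hat H_0(\xi)$, $\xi\in\RR^2$, have discrete spectrum in $[-2g,2g]$.

Fix $E_0\in(-g,g)$ that is not an eigenvalue at the four points $\xi\in\{0,\pi\}^2$. Let $n(\xi)$ be the net number of eigenvalues that move from $(-\infty,E_0]$ to $(E_0,\infty)$ along a path from $0$ to $\xi$. We call $H_0$ a \emph{strong topological insulator} if
\begin{equation}\label{eq:strong}
\sum_{\xi\in\{0,\pi\}^2}n(\xi)\ \text{ is odd.}
\end{equation}
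This is the surface form of the criterion of Fu, Kane and Mele \cite{FKM07}; see \cite{GP13} for the underlying bulk-edge correspondence. It holds, for example, when the clean surface carries a single Dirac cone.

\begin{theorem}\label{thm:4}
Let $H_0$ be a strong topological insulator and $H=\hat H_0+V$. Here $V$ is a random, Hermitian, on-site potential that commutes with $\TT$ and whose law is $\ZZ^2$-invariant. Assume that for some constant $b$, we have $|V(x)|\leq b$ everywhere and $|V(x)|\leq g$ when $x_3\geq b$. Define $M(\varphi,t)$ by \eqref{eq:M}, with $Q=\{0\}^2\times\NN$. If $\varphi\in C_c^\infty(-g,g)$ is real and equals $1$ on an interval $I$, then
\[
\limsup_{t\to\infty}\frac{M(\varphi,t)}t\ \geq\ \frac{2|I|}{\pi^2}.
\]
\end{theorem}

The disordered surface layer may thus have any strength and any thickness.

\subsection{Sketch of proof}
Our starting point is an idea of Drouot and Zhu \cite{DZ23}. They show that the topological invariant of a gapped Hamiltonian is determined by the restriction of that Hamiltonian to any one large ball. Two gapped operators that agree on such a ball can then be compared, whatever they do elsewhere. They use this to produce spectrum along curved interfaces.

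The operator $H$ has no gap. However, its Cayley transform $U=1+2i\eta G$ is a quasi-local unitary, so that
\[
\begin{pmatrix}0&U^*\\U&0\end{pmatrix}
\]
is a gapped Hamiltonian for every potential. This auxiliary insulator is time-reversal invariant. By \eqref{eq:kubo}, the conductivity of $H$ is one half of the density of $|[x_j,U]|^2$.

We apply the comparison principle of \cite{DZ23} to this density. We keep $V$ in one large square and replace the rest of the sample by periodic copies of that square. This changes the conductivity of the square by a boundary term only.

For a periodic potential, $U$ becomes a family of unitaries over the Brillouin zone, and the conductivity becomes its Dirichlet energy. The family carries a sign $\nu$. Switching off the potential shows that $\nu=(-1)^N$. When $\nu=-1$, the eigenvalues of the holonomy of the connection $d+\frac12U^*dU$ must sweep out the whole unit circle. Their speed is bounded by the curvature of this connection, and the curvature is bounded by the energy density. No constant is lost along the way.

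\subsection{Relation to existing results}
The closest argument in the physics literature is that of Nomura, Koshino and Ryu \cite{NKR07}. They observe that Kramers pairs on a torus switch partners when the boundary condition is twisted, which they interpret as an obstruction to localization. The value of the conductivity was studied numerically there and in \cite{BTBB07}, and through sigma models in \cite{OGM07,RMOF07}. These works do not establish a lower bound on it.

Rigorous proofs of topological delocalization in the plane have mostly relied on a jump of the Chern number \cite{BES94,GKS07,PRR26}. Such a jump gives a delocalized energy somewhere in a band. Here there is no Hall conductance, and the bound holds at every energy. For Dirac operators with a gap, localization near the band edges is proved in \cite{BCZ19}. For the scalar Anderson model on $\ZZ^2$ with uniformly distributed potential, a recent preprint \cite{OA26} proves pure point spectrum at all energies.

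Delocalization at the boundary of an insulator is well understood for one-dimensional edges, including time-reversal invariant ones \cite{BC24} and those with a mobility gap \cite{BY26}. In higher dimensions, Prodan and Schulz-Baldes \cite{PS16} treat the two complex symmetry classes by index theory. The boundary unitary used in \S\ref{sec:lattice} is standard in that theory. Their results do not cover the time-reversal invariant surfaces of Theorem \ref{thm:4}.

Schmidt and Umeda \cite{SU15} ask whether a scalar potential can open a gap in the spectrum of a massless Dirac operator. In the plane, Theorem \ref{thm:2} excludes this for all bounded potentials.

The topological step of our proof, Proposition \ref{prop:area}, adapts known ideas. The sign $\nu$ is a Pfaffian invariant of the type introduced in \cite{FK06,QHZ10}. Its expression through the eigenvalues of Wilson loops goes back to \cite{FK06,YQBFD11}. Yu, Herzog-Arbeitman and Bernevig \cite{YHB25} used these eigenvalues to bound from below the quantum metric of a periodic $\ZZ_2$ insulator. Proposition \ref{prop:area} is a version of their inequality for families of unitaries, and we prove it in full. What we add is that the conductivity of a gapless Dirac operator is such a metric, and that the bound survives arbitrary disorder with its sharp constant.

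\subsection{Open problems}
We do not determine the spectral type of $H$. Unbounded transport does not, by itself, exclude pure point spectrum. For disorder with short-range correlations, the conductivity is expected to diverge logarithmically as $\eta\to0$ \cite{BTBB07,NKR07}. Our bound does not capture this growth, since it also applies to $V\equiv E$, where it is an equality.

\subsection{Notations}
\begin{itemize}
\item $\Sigma(H)$ is the spectrum of $H$, and $\|\cdot\|_p$ is the Schatten norm of order $p$.
\item $B_r(x)$ is the open ball of radius $r$ about $x$, and $Q_n=n+Q$ for $n\in\ZZ^2$.
\item $\gamma\cdot e=\gamma_1e^{(1)}+\gamma_2e^{(2)}$ for a vector $e=(e^{(1)},e^{(2)})$.
\item $\BB=[-\frac12,\frac12]^2$ is the Brillouin zone.
\item The value of the constant $C$ may change from one occurrence to the next.
\end{itemize}

\section{The main propositions}

Theorem \ref{thm:2} follows from two statements. The first says that the conductivity is local. It plays the role of \cite[Proposition 1 and Lemma 3.2]{DZ23}. Given $\delta\in(0,1]$ and $n\in\ZZ^2$, set
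\[
w_n(V)=\Big(\int_{\RR^2}(1+|V(x)|)^4e^{-\delta|x-n|}\,dx\Big)^{1/4}.
\]

\begin{prop}\label{prop:loc}
There is a constant $C$, depending only on $\delta$ and $N$, with the following property. Let $V,V'$ be potentials. Let $z\in\CC$ satisfy $|z|\leq1/\delta$ and lie at distance at least $\delta$ from the spectra of $D+V$ and $D+V'$. Denote the two resolvents at $z$ by $G$ and $G'$. Then for every constant matrix $\Gamma$ of norm at most $1$ and every $n\in\ZZ^2$,
\begin{equation}\label{eq:size}
\|\1_{Q_n}G\Gamma G\|_2\leq C\,w_n(V)^2 .
\end{equation}
If moreover $V=V'$ on $B_r(n)$ for some $r\geq0$, then
\begin{equation}\label{eq:diff}
\|\1_{Q_n}(G\Gamma G-G'\Gamma G')\|_2\leq C\big(w_n(V)+w_n(V')\big)^2e^{-\delta r/4}.
\end{equation}
\end{prop}

The second is the periodic case, in which there is no error term.

\begin{prop}\label{prop:per}
Let $N$ be odd, and let $\Lambda$ be a square of side $L$ with sides parallel to orthonormal vectors $e_1,e_2$. If $V$ is a deterministic potential with periods $Le_1$ and $Le_2$, then for $\operatorname{Im}z>0$,
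\[
\sigma_\Lambda(z)[e_1]\cdot\sigma_\Lambda(z)[e_2]\geq\frac1{\pi^2}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:2} assuming Propositions \ref{prop:loc} and \ref{prop:per}]
1. Take $\delta=\min(1,\eta,1/|z|)$. Let $V'$ be the potential with periods $Le_1,Le_2$ that equals $V$ on $\Lambda$. Since $L\geq2$, a unit ball meets at most four period cells. Hence $\EE\int_{B_1(x)}|V'|^4\leq4\kappa$ for all $x$, and
\[
\EE\big(w_n(V)+w_n(V')\big)^4\leq C
\]
uniformly in $n$ and $\Lambda$.

2. Consider the random variables
\[
X_j=\frac{2\eta^2}{L^2}\big\|\1_\Lambda G'(\gamma\cdot e_j)G'\big\|_2^2,\qquad j=1,2.
\]
Proposition \ref{prop:per} gives $X_1X_2\geq\pi^{-2}$ for every realization of $V$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:EX}
\EE X_1\cdot\EE X_2\geq\big(\EE\sqrt{X_1X_2}\big)^2\geq\pi^{-2}.
\end{equation}

We split $\Lambda$ into the sets $\Lambda\cap Q_n$. The squared Hilbert--Schmidt norms add up over these sets. The potentials $V$ and $V'$ agree on $B_{r_n}(n)$, where $r_n$ is the distance from $n$ to $\RR^2\setminus\Lambda$. Therefore \eqref{eq:size} and \eqref{eq:diff} give $\EE X_j\leq C$ and
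\[
\big|\EE X_j-\sigma_\Lambda(z)[e_j]\big|\leq\frac C{L^2}\sum_{n:\,Q_n\cap\Lambda\neq\emptyset}e^{-\delta r_n/4}\leq\frac CL .
\]
Together with \eqref{eq:EX}, this proves \eqref{eq:box}.

3. Suppose that $\Sigma(H)\neq\RR$ with positive probability. Then there are rational numbers $E$ and $\delta>0$, with $|E|+1\leq1/\delta$, such that the event $\operatorname{dist}(E,\Sigma(H))\geq\delta$ has positive probability. The law of $V$ conditioned on this event still satisfies Assumption \ref{a1}. For this law, \eqref{eq:size} gives $\sigma_\Lambda(E+i\eta)[e_j]\leq C\eta^2$, uniformly in $\eta\in(0,1]$ and $L\geq2$. This contradicts \eqref{eq:box} if we first take $\eta$ small and then $L$ large.
\end{proof}

\section{Proof of Proposition \ref{prop:loc}}

\subsection{Weighted resolvents}
We may assume that $w_n(V)$ and $w_n(V')$ are finite. Let $\rho(x)=e^{-\delta|x-n|/4}$, so that $w_n(V)=\|(1+|V|)\rho\|_{L^4}$. The next lemma is a Combes--Thomas estimate \cite{CT73}.

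\begin{lemma}\label{lem:CT}
For $s\in\{0,1,2\}$ there is an operator $G_s$ such that
\[
\rho^sG=G_s\rho^s,\qquad\|G_s\|\leq2/\delta,\qquad\|\rho\,G_s\|_4\leq C\,w_n(V).
\]
\end{lemma}

\begin{proof}
Let $A=is\,\gamma\cdot\nabla\log\rho$. Its norm is at most $\delta/2$. So $G_s=(H+A-z)^{-1}$ exists and has norm at most $2/\delta$. Multiplication by $\rho^s$ preserves the domain of $H$, and $(H+A)\rho^s=\rho^sH$ there. This gives the first identity.

For $f\in L^2$ we have, in the sense of tempered distributions,
\[
(D-i)\rho\,G_sf=\rho f+YG_sf,\qquad Y=-i\gamma\cdot\nabla\rho-\rho\,(V+A-z+i).
\]
Hence $\rho\,G_s=(D-i)^{-1}\rho+(D-i)^{-1}Y\,G_s$. We have $|Y|\leq C(1+|V|)\rho$, and the symbol of $(D-i)^{-1}$ lies in $L^4(\RR^2)$. The last bound now follows from the Kato--Seiler--Simon inequality \cite[Theorem 4.1]{S05},
\[
\|f_1(-i\nabla)f_2(x)\|_4\leq C\|f_1\|_{L^4}\|f_2\|_{L^4}.\qedhere
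\]
\end{proof}

\subsection{Comparison of two potentials}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
1. On $Q_n$, $\rho$ is bounded below by a positive constant. Moreover $\rho^2G\Gamma G=(\rho G_1)\Gamma(\rho G_0)$. So \eqref{eq:size} follows from Lemma \ref{lem:CT} and H\"older's inequality. It implies \eqref{eq:diff} when $r\leq2$.

2. Let $r>2$. Choose $\chi\in C_c^\infty(B_r(n),[0,1])$, equal to $1$ on $B_{r-2}(n)$, with $|\nabla\chi|\leq1$. Since $V=V'$ on the support of $\chi$, we have $(H-z)\chi G'=\chi-(i\gamma\cdot\nabla\chi)G'$. Therefore
\[
G-G'=G(1-\chi)+G(i\gamma\cdot\nabla\chi)G'-(1-\chi)G'.
\]
For $s\in\{0,1\}$ this gives $\rho^{2+s}(G-G')=\Delta_s\rho^s$, where
\[
\Delta_s=(\rho G_{1+s})\big[\rho(1-\chi)+\rho\,(i\gamma\cdot\nabla\chi)G'_s\big]-\rho(1-\chi)\,(\rho G_s').
\]
On the supports of $1-\chi$ and $\nabla\chi$, we have $\rho\leq Ce^{-\delta r/4}$. Lemma \ref{lem:CT} then yields
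\[
\|\Delta_s\|_4\leq C\big(w_n(V)+w_n(V')\big)e^{-\delta r/4}.
\]

3. Finally,
\[
\rho^3(G\Gamma G-G'\Gamma G')=\rho^3(G-G')\Gamma G+\rho^3G'\Gamma(G-G')=\Delta_1\Gamma(\rho G_0)+(\rho G_2')\Gamma\Delta_0 .
\]
H\"older's inequality gives \eqref{eq:diff}.
\end{proof}

\section{Proof of Proposition \ref{prop:per}}

\subsection{Symmetric families of unitaries}\label{sec:families}
Let $W$ be a unitary such that $W-1$ is trace-class and all eigenvalues other than $1$ have even multiplicity. We let $q(W)$ be the product of these eigenvalues, each taken with half of its multiplicity. Then $q(W)^2=\det W$. Also $q(W)=\exp(\frac12\Tr\log W)$, for any branch of the logarithm that is continuous on $\Sigma(W)$ and vanishes at $1$. In particular, $q$ is continuous in trace norm.

Let $\HH$ be a Hilbert space with an antiunitary $\TT$ and two commuting unitaries $S_1,S_2$, such that $\TT^2=-1$ and $\TT S_j\TT^{-1}=S_j^{-1}$. From now on, $e_1,e_2$ is the standard basis of $\RR^2$. A \emph{symmetric family} is a map $U$ from $\BB$ to the unitaries of $\HH$, with $U-1$ smooth in trace norm, such that
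\begin{equation}\label{eq:sym}
\TT U(k)\TT^{-1}=U(-k)^*,\qquad U(k+e_j)=S_jU(k)S_j^{-1}\quad\text{whenever }k,\,k+e_j\in\BB .
\end{equation}

For $k\in\{0,\frac12\}^2$, the antiunitary $\TT_k=S_1^{2k_1}S_2^{2k_2}\TT$ satisfies
\[
\TT_k^2=-1,\qquad \TT_kU(k)\TT_k^{-1}=U(k)^*.
\]
It preserves each eigenspace of $U(k)$, so $q(U(k))$ is defined by Kramers' theorem. Write $\det U=e^{i\vartheta}$ with $\vartheta$ continuous on $\BB$, and set
\[
\epsilon(k)=q\big(U(k)\big)e^{-i\vartheta(k)/2}\in\{\pm1\},\qquad \nu(U)=\prod_{k\in\{0,1/2\}^2}\epsilon(k).
\]
The sign $\nu(U)$ does not depend on the choice of $\vartheta$. It is locally constant on the set of symmetric families, for the topology of uniform convergence in trace norm.

\subsection{Technical result}

\begin{prop}\label{prop:area}
If $\dim\HH<\infty$ and $U$ is a symmetric family with $\nu(U)=-1$, then
\[
\int_\BB\|\partial_1U\|_2\,\|\partial_2U\|_2\,dk\ \geq\ 8\pi .
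\]
\end{prop}

We need two facts of linear algebra, which are proved in Appendix \ref{app}. First, if $W(t)$ is a smooth path of unitary matrices over a compact interval, then
\begin{equation}\label{eq:sweep}
\operatorname{length}\Big(\bigcup_t\Sigma\big(W(t)\big)\Big)\leq\int\sum_{\Pi}\big\|\Pi\,W(t)^*W'(t)\,\Pi\big\|_1\,dt,
\end{equation}
where $\Pi$ runs over the eigenprojections of $W(t)$.

Second, fix an orthonormal basis of $\HH$. An antiunitary $\Theta$ with $\Theta^2=-1$ is then complex conjugation followed by an antisymmetric matrix. We denote the Pfaffian of this matrix by $\Pf\Theta$. If $\Theta,\Theta'$ are two such antiunitaries, then all eigenvalues of $\Theta\Theta'^{-1}$ have even multiplicity. Moreover, for any unitary $P$,
\begin{equation}\label{eq:pf}
q(\Theta\Theta'^{-1})=\frac{\Pf\Theta}{\Pf\Theta'},\qquad \Pf(P^{-1}\Theta P)=\frac{\Pf\Theta}{\det P}.
\end{equation}

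\begin{proof}[Proof of Proposition \ref{prop:area}]
1. We first define the holonomy. Let $a_j=U^*\partial_jU$. Let $P(k)$ be the unitary solution of
\[
\partial_2P=-\tfrac12a_2P,\qquad P(k_1,0)=1 .
\]
A subscript $\pm$ will denote the restriction to $k_2=\pm\frac12$. Set
\[
W(k_1)=P_-^{-1}S_2^{-1}P_+,\qquad k_1\in[0,\tfrac12].
\]
Since $\Tr a_2=i\partial_2\vartheta$, we have
\begin{equation}\label{eq:detP}
\det P(k)=e^{-i(\vartheta(k)-\vartheta(k_1,0))/2}.
\end{equation}
By \eqref{eq:sym}, the function $\vartheta_+-\vartheta_-$ takes values in $2\pi\ZZ$, so it is constant. Hence $\det W(k_1)$ does not depend on $k_1$.

2. Next we compute $q(W(s))$ for $s\in\{0,\frac12\}$. In this step we fix $k_1=s$ and write only the variable $t=k_2$. Let $T=\TT_{(s,0)}$. Then $TU(t)T^{-1}=U(-t)^*$. Differentiating this identity gives $TU'(t)=a_2(-t)\,TU(t)$. It follows that $Z(t)=TU(t)P(t)$ solves
\[
Z'(t)=\tfrac12\,TU'(t)P(t)=\tfrac12\,a_2(-t)Z(t).
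\]
The function $P(-t)\,TU(0)$ solves the same equation with the same initial value, so it equals $Z(t)$.

The antiunitaries $\Theta_0=TU(0)$ and $\Theta_+=S_2TU_+$ both have square $-1$. At $t=\frac12$, the identity just obtained reads $S_2P_-=\Theta_+P_+\Theta_0^{-1}$. Consequently
\[
W(s)=\Theta_0\big(P_+^{-1}\Theta_+P_+\big)^{-1}.
\]
We also have
\[
U(0)=T\Theta_0^{-1},\qquad U_+=(S_2T)\Theta_+^{-1},\qquad S_2=(S_2T)T^{-1}.
\]
So the eigenvalues of $W(s)$ and of $S_2$ have even multiplicity. Applying \eqref{eq:pf} to these four identities and using \eqref{eq:detP}, we obtain
\[
q\big(W(s)\big)=\frac{\Pf\Theta_0}{\Pf\Theta_+}\det P_+=\frac{q(U_+)\det P_+}{q(U(0))\,q(S_2)}=\frac{\epsilon(s,0)\,\epsilon(s,\frac12)}{q(S_2)} .
\]
Since $\nu(U)=-1$, we conclude that
\begin{equation}\label{eq:flip}
q\big(W(\tfrac12)\big)=-q\big(W(0)\big).
\end{equation}

3. We claim that the spectra of $W(k_1)$, $k_1\in[0,\frac12]$, cover the unit circle. If they do not, a single branch of the logarithm is continuous on all of them. The function $\exp(\frac12\Tr\log W(k_1))$ is then continuous. Its square $\det W$ is constant, so it is constant too. At the endpoints all multiplicities are even, so it equals $q(W)$ there. This contradicts \eqref{eq:flip}.

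4. We now bound the speed of the eigenvalues. Let $B=P^{-1}(\partial_1P+\frac12a_1P)$. From $\partial_2a_1-\partial_1a_2=[a_1,a_2]$ we get
\[
\partial_2B=P^{-1}\Big(\tfrac12(\partial_2a_1-\partial_1a_2)-\tfrac14[a_1,a_2]\Big)P=\tfrac14P^{-1}[a_1,a_2]P .
\]
Therefore
\begin{equation}\label{eq:stokes}
\|B_+-B_-\|_1\leq\frac12\int_{-1/2}^{1/2}\|\partial_1U\|_2\|\partial_2U\|_2\,dk_2 .
\end{equation}
By the definition of $B$, we have $\partial_1P_\pm=P_\pm B_\pm-\frac12a_{1,\pm}P_\pm$. By \eqref{eq:sym}, $a_{1,+}=S_2a_{1,-}S_2^{-1}$. So the terms containing $a_1$ cancel in the derivative of $W$, and
\[
W'=WB_+-B_-W .
\]
Thus $\Pi W^*W'\Pi=\Pi(B_+-B_-)\Pi$ for each eigenprojection $\Pi$ of $W$. The trace norms of these diagonal blocks add up to at most $\|B_+-B_-\|_1$.

5. Step 3, \eqref{eq:sweep} and \eqref{eq:stokes} give
\[
2\pi\leq\frac12\int_0^{1/2}\int_{-1/2}^{1/2}\|\partial_1U\|_2\|\partial_2U\|_2\,dk_2\,dk_1 .
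\]
By \eqref{eq:sym}, the integrand is even in $k$. So its integral over $\BB$ is at least $8\pi$.
\end{proof}

\subsection{Periodic Dirac operators}

\begin{proof}[Proof of Proposition \ref{prop:per}]
1. A rotation of the plane, combined with a spin rotation $e^{i\alpha\gamma_3}$, preserves $D$ and commutes with $\TT$. A dilation, applied to $x$, $V$ and $z$ together, preserves \eqref{eq:kubo}. We can also absorb $E$ into $V$. So we may assume that $\Lambda=[0,2\pi)^2$ and $z=i\eta$. Note that $V$ is bounded, since it is periodic and locally bounded.

We identify the periodic functions with $\ell^2(\ZZ^2,\CC^{2N})$ through their Fourier coefficients, indexed by $m$. The Bloch fibers of $H$ are
\[
H(k)=\gamma\cdot(k+m)+V,\qquad k\in\BB,
\]
where the bounded operator $V$ does not depend on $k$. Let $G(k)=(H(k)-i\eta)^{-1}$. Then $\partial_jG(k)=-G(k)\gamma_jG(k)$, and
\begin{equation}\label{eq:bloch}
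\sigma_\Lambda(z)[e_j]=\frac{\eta^2}{2\pi^2}\int_\BB\|\partial_jG(k)\|_2^2\,dk .
\end{equation}

2. We remove the high momenta in a way that preserves unitarity. Let $\chi\in C_c^\infty(B_2(0),[0,1])$ be even and equal to $1$ on $B_1(0)$. For a large integer $K$, let $\chi_K(p)=\chi(p/K)$ and
\[
R(p)=(\gamma\cdot p-i\eta)^{-1},\qquad R_K(p)=\chi_K(p)\big(\gamma\cdot p-i\eta\chi_K(p)\big)^{-1}.
\]
These functions are smooth and agree for $|p|\leq K$. For $|p|\geq K$, they are $O(|p|^{-1})$ and their gradients are $O(|p|^{-2})$, uniformly in $K$. So as $K\to\infty$,
\begin{equation}\label{eq:RK}
\sup_p|R_K(p)-R(p)|\to0,\qquad\|\nabla R_K-\nabla R\|_{L^2(\RR^2)}\to0 .
\end{equation}
On the fiber over $k$, they act by multiplication, with $p=k+m$.

Let $\Pi_k$ be the projection onto the finitely many modes $m$ with $\chi_K(k+m)\neq0$. On its range, define
\[
G_K(k)=\Big(\frac{\gamma\cdot p}{\chi_K(p)}+\Pi_kV\Pi_k-i\eta\Big)^{-1},
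\]
and extend this operator by zero. Then $\|G_K\|\leq1/\eta$, and $U_K=1+2i\eta G_K$ is unitary.

We have the resolvent identities $G_K=R_K-R_KVG_K=R_K-G_KVR_K$. They show that $1+R_KV$ has inverse $1-G_KV$, and that $G_K=(1+R_KV)^{-1}R_K$. So $G_K$ is smooth in $k$ and continuous in $V$. Moreover,
\[
G_K-G=(1-G_KV)(R_K-R)(1-VG),\qquad \partial_jG_K=(1-G_KV)(\partial_jR_K)(1-VG_K),
\]
and the second formula also holds without the subscript $K$. By \eqref{eq:RK}, $G_K\to G$ in norm, uniformly in $k$. Since $\nabla R\in L^2(\RR^2)$, \eqref{eq:RK} then gives $\int_\BB\|\partial_jG_K-\partial_jG\|_2^2\,dk\to0$. Hence \eqref{eq:bloch} becomes
\begin{equation}\label{eq:limit}
\sigma_\Lambda(z)[e_j]=\lim_{K\to\infty}\frac1{8\pi^2}\int_\BB\|\partial_jU_K\|_2^2\,dk .
\end{equation}

3. The relations \eqref{eq:sym} hold for $U_K$, with the shifts $(S_ju)(m)=u(m+e_j)$. For $k\in\BB$, the operator $U_K(k)-1$ only involves modes with $|m_1|,|m_2|\leq2K$. We restrict $U_K$ to the finite-dimensional space $\HH$ of modes with $|m_1|,|m_2|\leq2K+1$, and we replace $S_1,S_2$ by the cyclic shifts of this box. These agree with the original shifts on the modes that carry $U_K-1$. They commute, and $\TT$ conjugates them to their inverses. So $U_K$ is a symmetric family on $\HH$.

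4. Along the path of potentials $tV$, $t\in[0,1]$, the sign $\nu(U_K)$ is constant. We compute it for $V=0$. Then $U_K(k)$ is the direct sum over $m$ of the matrices
\[
u(p)=\big(\gamma\cdot p+i\eta\chi_K(p)\big)\big(\gamma\cdot p-i\eta\chi_K(p)\big)^{-1},\qquad p=k+m.
\]
The eigenvalues of $u(p)$ are $(|p|+i\eta\chi_K)/(|p|-i\eta\chi_K)$ and its inverse, each $N$ times. So $\det u(p)=1$, and we may take $\vartheta=0$.

Let $k\in\{0,\frac12\}^2$. The nonzero momenta $p\in k+\ZZ^2$ with $u(p)\neq1$ come in pairs $\pm p$. Each pair contributes $\det u(p)=1$ to $q(U_K(k))$. The momentum $p=0$ occurs only for $k=0$. There $u(0)=-1$ on $\CC^{2N}$, which contributes $(-1)^N$. Thus $\nu(U_K)=(-1)^N=-1$.

5. Proposition \ref{prop:area} and the Cauchy--Schwarz inequality give
\[
\int_\BB\|\partial_1U_K\|_2^2\,dk\cdot\int_\BB\|\partial_2U_K\|_2^2\,dk\geq(8\pi)^2 .
\]
By \eqref{eq:limit}, $\sigma_\Lambda(z)[e_1]\cdot\sigma_\Lambda(z)[e_2]\geq(8\pi)^2/(8\pi^2)^2=\pi^{-2}$.
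\end{proof}

\section{From conductivity to transport}\label{sec:transport}

An operator $A$ depending on $V$ is \emph{covariant} if translating $V$ by $n\in\ZZ^2$ conjugates $A$ by the same translation. For such an operator, Assumption \ref{a2} gives
\[
\tn{A}^2:=\EE\|\1_QA\|_2^2=\sum_n\EE\|\1_QA\1_{Q_n}\|_2^2=\sum_n\EE\|\1_{Q_{-n}}A\1_Q\|_2^2=\EE\|A\1_Q\|_2^2 .
\]
It follows that $\tn{A^*}=\tn{A}$. It also follows that $\tn{A_1AA_2}\leq\tn{A}$ whenever $A_1,A_2$ are covariant contractions.

\begin{proof}[Proof of Theorem \ref{thm:3}]
1. We first check that $M(\varphi,0)<\infty$. By \eqref{eq:size}, $\tn{G(i)^2}$ and $\tn{G(i)\gamma_jG(i)}$ are finite. In particular $\tn{\varphi(H)}<\infty$. Let $U=1+2iG(i)$. We can write $\varphi(H)=\sum_{l\in\ZZ}c_lU^l$, with rapidly decreasing coefficients $c_l$. By the Leibniz rule,
\[
\tn{[x_j,U^l]}\leq2|l|\,\tn{G(i)\gamma_jG(i)},
\]
so $\tn{[x_j,\varphi(H)]}<\infty$. It remains to write $x_j\varphi(H)\1_Q=[x_j,\varphi(H)]\1_Q+\varphi(H)\1_Qx_j$.

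2. Let $\eta=1/(2\tau)\leq1$ and $G=G(E+i\eta)=i\int_0^\infty e^{-it(H-E-i\eta)}dt$. Plancherel's formula in $E$ gives
\begin{equation}\label{eq:planch}
\frac1{\tau^2}\int_0^\infty e^{-t/\tau}M(\varphi,t)\,dt\ \geq\ \frac{2\eta^2}\pi\sum_{j=1}^2\int_{\supp\varphi}\EE\big\|x_jG\varphi(H)\1_Q\big\|_2^2\,dE .
\end{equation}
We regard the right-hand side as a squared Hilbert norm, and we decompose
\begin{equation}\label{eq:three}
x_jG\varphi(H)\1_Q=-i\varphi(E)\,G\gamma_jG\1_Q-iG\gamma_jG\big(\varphi(H)-\varphi(E)\big)\1_Q+Gx_j\varphi(H)\1_Q .
\end{equation}

3. By Theorem \ref{thm:1}, $\Tr\sigma\geq2\sqrt{\det\sigma}\geq2/\pi$. So the squared norm of the first term in \eqref{eq:three} is
\[
\frac1\pi\int\varphi(E)^2\Tr\sigma(E+i\eta)\,dE\ \geq\ \frac2{\pi^2}\int\varphi^2 .
\]
Since $\int_\RR G^*G\,dE=\pi/\eta$, the squared norm of the third term is at most $2\eta M(\varphi,0)$.

For the second term we use two elementary bounds, uniform in $\lambda\in\RR$:
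\[
\sup_{E\in\supp\varphi}\frac{|\varphi(\lambda)-\varphi(E)|}{|\lambda-E-i\eta|}\leq\frac C{|\lambda-i|},\qquad\int_{\supp\varphi}\frac{dE}{|\lambda-E-i\eta|^2}\leq\frac C{\eta\,|\lambda-i|^2}.
\]
They show that its squared norm is at most
\[
C\eta^2\sum_j\int_{\supp\varphi}\tn{G\gamma_jG(i)}^2\,dE\leq C\eta\sum_j\tn{G(i)\gamma_jG(i)}^2 .
\]
Thus the last two terms in \eqref{eq:three} tend to $0$ as $\eta\to0$. The theorem follows from \eqref{eq:planch} and the triangle inequality.
\end{proof}

\section{Surfaces of strong topological insulators}\label{sec:lattice}

In this section we work in the setting of Theorem \ref{thm:4}. We define $\tn{\cdot}$ as in \S\ref{sec:transport}, with $Q_n=\{n\}\times\NN$. The following lemma takes the place of Theorem \ref{thm:1}.

\begin{lemma}\label{lem:surface}
Let $u:\RR\to\{|\zeta|=1\}$ have winding number $1$, with $u-1\in C_c^\infty(-g,g)$. Then
\[
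\tn{[x_1,u(H)]}^2+\tn{[x_2,u(H)]}^2\geq\frac4\pi .
\]
\end{lemma}

\begin{proof}
1. We start with locality. Let $v\in C_c^\infty(-g,g)$ and $\ell\in\NN$. On a bounded interval, $v$ is within $O(r^{-\ell})$ of a polynomial of degree $r$. Since $H$ has finite range, this has two consequences. First, $v(H)(x,y)=O(|x-y|^{-\ell})$. Second, $v(H)(x,y)$ changes by $O(r^{-\ell})$ if $H$ is modified outside $B_r(x)$, with its range and norm kept bounded.

We apply the second fact to the operator $H_0+V\1_{x_3\geq b}$ on $\ZZ^3$, which has no spectrum in $(-g,g)$. Together with the first fact, this gives
\begin{equation}\label{eq:decay}
|v(H)(x,y)|\leq C_\ell\,(1+|x-y|+x_3)^{-\ell}.
\end{equation}
The constant is uniform over all potentials that obey the bounds of Theorem \ref{thm:4}.

Take $v=u-1$. Then $\|\1_{Q_n}[x_j,u(H)]\|_2^2$ is uniformly bounded. It changes by $o(1)$ as $r\to\infty$, uniformly, when $V$ is modified at horizontal distance at least $r$ from $n$. As in the proof of Theorem \ref{thm:2}, we can therefore replace $V$ by the periodic extension of its restriction to $[0,L)^2\times\NN$, average over $n\in[0,L)^2$, and let $L\to\infty$. It suffices to prove, for $L\ZZ^2$-periodic $V$, that
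\begin{equation}\label{eq:perlat}
\frac1{L^2}\sum_{n\in[0,L)^2}\sum_{j=1}^2\|\1_{Q_n}[x_j,u(H)]\|_2^2\geq\frac4\pi .
\end{equation}

2. Let $H(k)=e^{-2\pi ik\cdot x/L}He^{2\pi ik\cdot x/L}$, acting on $L\ZZ^2$-periodic functions, and let $U(k)=u(H(k))$. By \eqref{eq:decay}, $U-1$ is smooth in trace norm. So $U$ is a symmetric family, with $S_j=e^{-2\pi ix_j/L}$. The left-hand side of \eqref{eq:perlat} equals
\begin{equation}\label{eq:dirlat}
\frac1{4\pi^2}\int_\BB\big(\|\partial_1U\|_2^2+\|\partial_2U\|_2^2\big)\,dk .
\end{equation}

3. We claim that $\nu(U)=-1$. By \eqref{eq:decay}, $U$ varies continuously in trace norm along the path $tV$, $t\in[0,1]$. So we may take $V=0$. Write $u=e^{2\pi if}$, where $f$ is smooth, equal to $0$ on $(-\infty,-g]$ and to $1$ on $[g,\infty)$. The function
\[
\vartheta_0(\xi)=2\pi\Tr\big(f-\1_{(E_0,\infty)}\big)\big(\hat H_0(\xi)\big)+2\pi n(\xi)
\]
is a continuous argument of $\det u(\hat H_0(\xi))$. This determinant is even and $2\pi\ZZ^2$-periodic. Hence $\vartheta_0$ is even. It is also periodic, because the constant $\vartheta_0(\xi+2\pi e_j)-\vartheta_0(\xi)$ vanishes at $\xi=-\pi e_j$.

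The operator $H(k)$ is the direct sum of the $\hat H_0(\xi)$ with $\xi=2\pi(k+m)/L$, $m\in(\ZZ/L\ZZ)^2$. We take for $\vartheta(k)$ the corresponding sum of the $\vartheta_0(\xi)$. As $k$ runs over $\{0,\frac12\}^2$, $\xi$ runs once over $\frac\pi L\ZZ^2/2\pi\ZZ^2$, and $\pm\xi$ belong to the same $k$. A pair $\xi\neq-\xi$ contributes $\det u(\hat H_0(\xi))\,e^{-i\vartheta_0(\xi)}=1$ to $\nu(U)$. A point $\xi\in\{0,\pi\}^2$ contributes
\[
q\big(u(\hat H_0(\xi))\big)\,e^{-i\vartheta_0(\xi)/2}=(-1)^{n(\xi)}.
\]
The claim now follows from \eqref{eq:strong}.

4. We return to a general periodic $V$ and reduce to finite dimension. Let $\Pi_K=\1_{x_3\leq K}$, which commutes with $\TT$, $S_1$ and $S_2$. Set
\[
Y_K=1+\Pi_K(U-1)\Pi_K,\qquad U_K=Y_K(Y_K^*Y_K)^{-1/2}.
\]
By \eqref{eq:decay}, $Y_K-U$ and its first derivatives tend to $0$ in trace norm, uniformly on $\BB$. So $U_K$ is defined for large $K$, and $U_K-U$ tends to $0$ in the same sense. The relations \eqref{eq:sym} pass from $U$ to $Y_K$, and then to its unitary part $U_K$. Hence $U_K$ is a symmetric family on the range of $\Pi_K$, with $\nu(U_K)=-1$ for large $K$.

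By Proposition \ref{prop:area}, \eqref{eq:dirlat} is at least $2\cdot8\pi/(4\pi^2)=4/\pi$. This proves \eqref{eq:perlat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
1. Since $x_j\1_Q=0$ for $j=1,2$, we have $M(\varphi,t)=\sum_j\tn{[x_j,e^{-itH}\varphi(H)]}^2$. This function is even in $t$, and it is locally bounded by \eqref{eq:decay}. Let $c$ be any number larger than $\limsup_{t\to\infty}M(\varphi,t)/t$. Then $M(\varphi,t)\leq c|t|+C$ for all $t$.

2. Let $u:\RR\to\{|\zeta|=1\}$ have winding number $1$, with $v=u-1\in C_c^\infty(\RR)$. Write $v(\lambda)=\int\hat v(t)e^{it\lambda}dt$. Let $I'$ be a compact interval in the interior of $I$. For $E\in I'$ and small $\eta$,
\[
u\Big(\frac{H-E}\eta\Big)-1=v\Big(\frac{H-E}\eta\Big)\varphi(H)=\int\hat v(t)\,e^{-itE/\eta}\,e^{itH/\eta}\varphi(H)\,dt .
\]
We apply Lemma \ref{lem:surface} for each $E\in I'$ and use Plancherel's formula in $E$:
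\[
\frac{4|I'|}\pi\leq2\pi\eta\int|\hat v(t)|^2M(\varphi,t/\eta)\,dt\leq2\pi\int|\hat v(t)|^2\big(c|t|+C\eta\big)\,dt .
\]
Letting $\eta\to0$ and $I'\uparrow I$, we obtain
\begin{equation}\label{eq:c}
\frac{2|I|}{\pi^2}\leq c\int|t|\,|\hat v(t)|^2\,dt .
\end{equation}

3. The function $u_0(\lambda)=(\lambda-i)/(\lambda+i)$ has winding number $1$. For $v_0=u_0-1$ we have $\hat v_0(t)=-2e^{-t}\1_{t>0}$, so $\int|t||\hat v_0|^2=1$. For $\lambda\neq0$, $u_0(\lambda)=\exp(-2i\arctan(1/\lambda))$. Cutting off this exponent smoothly at large $|\lambda|$ produces functions $u$ as in Step 2, with $v\to v_0$ in $H^1(\RR)$. The integral in \eqref{eq:c} then tends to $1$, and $c\geq2|I|/\pi^2$.
\end{proof}

\section{Optimality, and failure for an even number of cones}\label{sec:even}

Two cones admit a time-reversal invariant mass. On $\CC^2\otimes\CC^2$, the constant matrix
\[
V=\mu\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad\mu>0,
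\]
commutes with $\TT$ and anticommutes with $D$. Thus $H^2=-\Delta+\mu^2$, and the symbol of $G(i\eta)^*G(i\eta)$ is the scalar $(|p|^2+\mu^2+\eta^2)^{-1}$. For a unit vector $e$, each of the two cones contributes to $\sigma_Q(i\eta)[e]$ the amount
\[
2\eta^2\int_{\RR^2}\frac{2}{(|p|^2+\mu^2+\eta^2)^2}\,\frac{dp}{4\pi^2}=\frac1\pi\cdot\frac{\eta^2}{\mu^2+\eta^2}.
\]
The same computation with $\mu=0$ shows that a free cone contributes exactly $1/\pi$, for every $\eta$.

If $N$ is odd, we give this mass to all cones but one. Then $\sigma(i\eta)\to\pi^{-1}\operatorname{Id}$ as $\eta/\mu\to0$. So the constant in Theorem \ref{thm:1} cannot be improved.

If $N$ is even, we give this mass to all cones. Then $H$ has no spectrum in $(-\mu,\mu)$, and $\sigma(i\eta)\to0$ as $\eta\to0$. So Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} all fail for even $N$.

\appendix
\section{Proof of some auxiliary facts}\label{app}

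\begin{proof}[Selfadjointness of $H$]
Consider $D+V$ on $C_c^\infty$. Since $V$ is locally bounded, the domain of its adjoint is
\[
\{\psi\in L^2\cap H^1_{\mathrm{loc}}:\ (D+V)\psi\in L^2\}.
\]
This space is preserved by bounded Lipschitz multipliers. Suppose that $\psi$ belongs to it and that $(D+V\mp i)\psi=0$. Let $\chi_r=\chi(\cdot/r)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Then $\chi_r\psi$ is a compactly supported $H^1$ function, so
\[
\|\chi_r\psi\|\leq\|(D+V\mp i)\chi_r\psi\|=\|(\gamma\cdot\nabla\chi_r)\psi\|\leq\frac Cr\|\psi\| .
\]
Letting $r\to\infty$ gives $\psi=0$. Both deficiency indices therefore vanish.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sweep}]
Subdivide the parameter interval so that, on each piece, some point of the circle stays outside $\Sigma(W(t))$. On one piece, write the eigenvalues as $e^{i\theta_l(t)}$, where the $\theta_l$ are the ordered eigenvalues of the smooth Hermitian matrix $-i\log W(t)$. These functions are Lipschitz. So the length that they sweep out is at most $\int\sum_l|\theta_l'|\,dt$.

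At almost every $t$, all the $\theta_l$ are differentiable. By first-order perturbation theory \cite[Theorem II.5.4]{K76}, the derivatives of those attached to an eigenprojection $\Pi$ are the eigenvalues of $-i\,\Pi W^*W'\Pi$ on the range of $\Pi$. Hence $\sum_l|\theta_l'|=\sum_\Pi\|\Pi W^*W'\Pi\|_1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:pf}]
Write $\Theta\psi=A\overline\psi$ and $\Theta'\psi=A'\overline\psi$, with $A,A'$ unitary. The condition $\Theta^2=-1$ means that $A^{\mathsf T}=-A$, and likewise for $A'$. We have $\Theta\Theta'^{-1}=AA'^{-1}$ and
\[
\det(AA'^{-1}-\lambda)=\Big(\frac{\Pf(A-\lambda A')}{\Pf A'}\Big)^2 .
\]
So all multiplicities are even. The polynomial in parentheses has leading term $(-\lambda)^{\dim\HH/2}$. It therefore equals $\prod_l(\lambda_l-\lambda)$, where each eigenvalue $\lambda_l$ appears with half of its multiplicity. Setting $\lambda=0$ gives the first identity.

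The matrix of $P^{-1}\Theta P$ is $P^{-1}A(P^{-1})^{\mathsf T}$. Its Pfaffian is $\Pf A/\det P$, which is the second identity.
\end{proof}

\begin{thebibliography}{YQBFD11}

\bibitem[AW15]{AW15} M. Aizenman and S. Warzel, \emph{Random operators}, Grad. Stud. Math. 168, Amer. Math. Soc., 2015.

\bibitem[BCZ19]{BCZ19} J.-M. Barbaroux, H. D. Cornean and S. Zalczer, \emph{Localization for gapped Dirac Hamiltonians with random perturbations: application to graphene antidot lattices}, Doc. Math. 24 (2019).

\bibitem[BTBB07]{BTBB07} J. H. Bardarson, J. Tworzyd{\l}o, P. W. Brouwer and C. W. J. Beenakker, \emph{One-parameter scaling at the Dirac point in graphene}, Phys. Rev. Lett. 99 (2007), 106801.

\bibitem[BY26]{BY26} S. Becker and M. Yang, \emph{Don't mind the gap: absolutely continuous edge spectrum in a mobility gap}, arXiv:2609.25000.

\bibitem[BES94]{BES94} J. Bellissard, A. van Elst and H. Schulz-Baldes, \emph{The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. 35 (1994), 5373--5451.

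\bibitem[BC24]{BC24} A. Bols and C. Cedzich, \emph{Absolutely continuous edge spectrum of topological insulators with an odd time-reversal symmetry}, Lett. Math. Phys. 114 (2024).

\bibitem[CT73]{CT73} J.-M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem[DZ23]{DZ23} A. Drouot and X. Zhu, \emph{Topological edge spectrum along curved interfaces}, arXiv:2311.00918.

\bibitem[F86]{F86} E. Fradkin, \emph{Critical behavior of disordered degenerate semiconductors. II}, Phys. Rev. B 33 (1986), 3263.

\bibitem[FK06]{FK06} L. Fu and C. L. Kane, \emph{Time reversal polarization and a $Z_2$ adiabatic spin pump}, Phys. Rev. B 74 (2006), 195312.

\bibitem[FKM07]{FKM07} L. Fu, C. L. Kane and E. J. Mele, \emph{Topological insulators in three dimensions}, Phys. Rev. Lett. 98 (2007), 106803.

\bibitem[GKS07]{GKS07} F. Germinet, A. Klein and J. H. Schenker, \emph{Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. 166 (2007), 215--244.

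\bibitem[GP13]{GP13} G. M. Graf and M. Porta, \emph{Bulk-edge correspondence for two-dimensional topological insulators}, Comm. Math. Phys. 324 (2013), 851--895.

\bibitem[K76]{K76} T. Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[LFSG94]{LFSG94} A. W. W. Ludwig, M. P. A. Fisher, R. Shankar and G. Grinstein, \emph{Integer quantum Hall transition: an alternative approach and exact results}, Phys. Rev. B 50 (1994), 7526.

\bibitem[NKR07]{NKR07} K. Nomura, M. Koshino and S. Ryu, \emph{Topological delocalization of two-dimensional massless Dirac fermions}, Phys. Rev. Lett. 99 (2007), 146806.

\bibitem[OA26]{OA26} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint (2026), github.com/openai/math.

\bibitem[OGM07]{OGM07} P. M. Ostrovsky, I. V. Gornyi and A. D. Mirlin, \emph{Quantum criticality and minimal conductivity in graphene with long-range disorder}, Phys. Rev. Lett. 98 (2007), 256801.

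\bibitem[PRR26]{PRR26} G. Panati, C. Rojas-Molina and V. Rossi, \emph{Dynamical delocalization in disordered 2D Chern insulators}, arXiv:2604.27194.

\bibitem[PS16]{PS16} E. Prodan and H. Schulz-Baldes, \emph{Bulk and boundary invariants for complex topological insulators}, Springer, 2016.

\bibitem[QHZ10]{QHZ10} X.-L. Qi, T. L. Hughes and S.-C. Zhang, \emph{Topological invariants for the Fermi surface of a time-reversal-invariant superconductor}, Phys. Rev. B 81 (2010), 134508.

\bibitem[RMOF07]{RMOF07} S. Ryu, C. Mudry, H. Obuse and A. Furusaki, \emph{$Z_2$ topological term, the global anomaly, and the two-dimensional symplectic symmetry class of Anderson localization}, Phys. Rev. Lett. 99 (2007), 116601.

\bibitem[SU15]{SU15} K. M. Schmidt and T. Umeda, \emph{Schnol's theorem and spectral properties of massless Dirac operators with scalar potentials}, Lett. Math. Phys. 105 (2015).

\bibitem[S05]{S05} B. Simon, \emph{Trace ideals and their applications}, second edition, Amer. Math. Soc., 2005.

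\bibitem[YHB25]{YHB25} J. Yu, J. Herzog-Arbeitman and B. A. Bernevig, \emph{Universal Wilson loop bound of quantum geometry}, Phys. Rev. Lett. 135 (2025).

\bibitem[YQBFD11]{YQBFD11} R. Yu, X.-L. Qi, A. Bernevig, Z. Fang and X. Dai, \emph{Equivalent expression of $\ZZ_2$ topological invariant for band insulators using the non-Abelian Berry connection}, Phys. Rev. B 84 (2011), 075119.

\end{thebibliography}

\end{document}
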